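\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Widder's theorem for the semilinear heat equation]{The semilinear heat
equation with no restrictions at infinity:\\ the exact range of Widder's
uniqueness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Semilinear heat equation, Widder's theorem, uniqueness classes,
non-uniqueness, Sobolev exponent, anti-periodic solutions}

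\begin{abstract}
We study nonnegative classical solutions of $u_t-\Delta u=u^p$ in $\R^n$, with
no assumption on their behaviour at infinity. We prove that they are always
determined by their continuous initial data if and only if $(n-2)p<n+2$. For
every other $p$ we construct a smooth positive datum that gives rise to a
continuum of global positive solutions, all smooth up to the initial time. In
that range we also find the optimal growth condition: for nondecreasing $h$,
uniqueness holds among solutions bounded by a multiple of $h(|x|)^{2/(p-1)}$ if
and only if $\int^\infty dr/h(r)=\infty$.
\end{abstract}
\maketitle

\section{Introduction, setting and statements of the main results}

Solutions of the heat equation in $\R^n$ are not determined by their initial
data, unless their growth at infinity is restricted. The optimal restriction was
found by T\"acklind \cite{Ta}. A theorem of Widder \cite{W} shows that no
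restriction is needed for \emph{nonnegative} solutions. This property is shared
by several nonlinear equations, among them the porous medium equation \cite{DK},
the fast diffusion equation \cite{HP} and the equation with absorption
$u_t-\Delta u=-u^p$, see \cite{B,EP}. We ask whether it holds for the equation
with a \emph{source}, that is, for the problem
\begin{equation}\label{P}
\begin{cases}
u_t-\Delta u=u^p & \text{in }\R^n\times(0,T),\\
u=u_0 & \text{in }\R^n\times\{0\},
\end{cases}
\end{equation}
where $p>1$ and $u_0\ge0$ is continuous. The monograph \cite{QS} describes the
large literature on \eqref{P}.

Problem \eqref{P} is well posed in $L^\infty(\R^n)$ and, in suitable classes of
solutions, in $L^q(\R^n)$ for $q\ge1$, $q>n(p-1)/2$, see \cite{BC,QS}. Many
examples of non-uniqueness are also known. Haraux and Weissler \cite{HW} found,
for $1+2/n<p<(n+2)/(n-2)_+$, a positive solution that tends to zero in $L^1$ as
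$t\to0$. Singular steady states, and data close to them, lead to non-uniqueness
in \cite{NS,GV,SW}. Recent results include \cite{GHLL}, where unstable expanding
solutions are used, and \cite{HM,To}. In all these examples the datum or one of
the solutions is \emph{locally unbounded} near $t=0$. They concern the sense in
which the datum is attained, and leave open whether solutions that are continuous
up to $t=0$ are unique. To our knowledge neither a counterexample nor an optimal
uniqueness class was known for such solutions.

Our results are the following.
\begin{itemize}
\item Widder's theorem \emph{holds} for \eqref{P} below the Sobolev exponent,
see Theorem \ref{sub}. This part is a fairly direct consequence of Quittner's
universal bound \cite{Q}.
\item It \emph{fails} for every other exponent, see Theorem \ref{non}, which is
the main result of the paper. The solutions that we construct are positive,
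global in time, $C^\infty$ up to $t=0$, and grow at most polynomially.
\item Where it fails, an integral condition on the growth is \emph{necessary and
sufficient} for uniqueness, see Theorem \ref{class} and Corollary \ref{cor}. The
critical growth is close to $|x|^{2/(p-1)}$, far below the Gaussian growth allowed
for the heat equation.
\end{itemize}

Non-uniqueness arises as follows. We build a solution $U$ that stays close, for a
fixed time, to a sequence of increasingly concentrated unstable steady states,
which we call \emph{spikes}, centred at points that go to infinity. If one spike
is pushed down, the deficit diffuses to the preceding one, which amplifies it and
passes it on. The delays are summable. Hence a truncation of the datum, however
distant, has an effect that does not tend to zero, and the minimal solution
differs from $U$.

Related mechanisms are known. A branching Brownian motion with branching rate
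$|x|^b$ explodes exactly when $b>2$, as observed by It\^o and McKean, see
\cite{HH}. Cascades of instabilities were recently used for the planar Euler
equations by Coiculescu \cite{Co} and by Hou, Qin, Song and Zhang \cite{HQSZ},
who also obtain an integral criterion. There the unstable configuration is an
exact steady state. Here the spikes interact through their tails and their rates
of instability are unbounded, so the main difficulty is to keep all of them alive
for the same time. We do this by looking for a correction that is
\emph{anti-periodic} in time. Anti-periodicity gives an energy estimate that needs
no coercivity, an observation that goes back to Okochi \cite{O} and Haraux
\cite{H}. Lemma \ref{anti} is a weighted version of that estimate.

\subsection{Notation and classes of solutions}
We write $B(x,r)$ for Euclidean balls, $e^{t\Delta}$ for convolution with the
Gauss kernel $(4\pi t)^{-n/2}e^{-|x|^2/(4t)}$, and
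\[
\theta:=\frac2{p-1},\qquad
p_S=p_S(n):=\begin{cases}\frac{n+2}{n-2}&\text{if }n\ge3,\\
\infty&\text{if }n\le2.\end{cases}
\]

\begin{definition}\label{def}
Let $0<T\le\infty$. A \emph{solution} of \eqref{P} is a nonnegative function
\[
u\in C(\R^n\times[0,T))\cap C^{2,1}(\R^n\times(0,T))
\]
that satisfies \eqref{P} pointwise. Given a nondecreasing function
$h:[0,\infty)\to[1,\infty)$, we say that $u\in\cK_h$ if $h(|x|)^{-\theta}u(x,t)$
is bounded in $\R^n\times[0,T']$ for every $T'<T$.
\end{definition}

Sub- and supersolutions are continuous and satisfy their inequalities in the
sense of distributions. We apply the comparison principle only in bounded
cylinders, or to functions that are bounded on the relevant side, with bounded
coefficients.

\subsection{Main results}
The first two theorems give uniqueness.

\begin{theorem}[Uniqueness below the Sobolev exponent]\label{sub}
Let $1<p<p_S$. Then problem \eqref{P} has at most one solution for every
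continuous $u_0\ge0$.
\end{theorem}

\begin{theorem}[Uniqueness under a growth condition]\label{class}
Let $p>1$ and let $h:[0,\infty)\to[1,\infty)$ be nondecreasing, with
\begin{equation}\label{osgood}
\int_0^\infty\frac{dr}{h(r)}=\infty.
\end{equation}
Then problem \eqref{P} has at most one solution in $\cK_h$ for every continuous
$u_0\ge0$.
\end{theorem}

The next theorem shows that both are optimal.

\begin{theorem}[Non-uniqueness of smooth global solutions]\label{non}
Let $n\ge3$ and $p\ge p_S$. Let $h:[0,\infty)\to[1,\infty)$ be nondecreasing, and
suppose that \eqref{osgood} fails. Then there exist a positive function
$u_0\in C^\infty(\R^n)$, constants $C,\sigma_0>0$ and positive solutions
\[
u^{(\sigma)}\in C^\infty(\R^n\times[0,\infty)),\qquad 0\le\sigma\le\sigma_0,
\]
of \eqref{P} with $T=\infty$ and datum $u_0$, such that
\[
u^{(\sigma)}(x,t)\le C\,h(|x|)^{\theta}\qquad\text{for all }x\in\R^n,\ t\ge0.
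\]
If $\sigma<\sigma'$, then $u^{(\sigma)}=u^{(\sigma')}$ for $t\le\sigma$ and
$u^{(\sigma)}<u^{(\sigma')}$ in $\R^n\times(\sigma,\infty)$.
\end{theorem}

\begin{corollary}\label{cor}
Let $p>1$.
\begin{itemize}
\item[(a)] Problem \eqref{P} has at most one solution for every continuous
$u_0\ge0$ if and only if $p<p_S$.
\item[(b)] Let $p\ge p_S$. Then uniqueness holds in $\cK_h$ if and only if
\eqref{osgood} holds. In particular, for $\alpha,\beta\ge0$, uniqueness holds among
solutions bounded by a multiple of
\[
(1+|x|)^\alpha\,[\log(e+|x|)]^\beta
\]
if and only if either $\alpha<\theta$, or $\alpha=\theta$ and $\beta\le\theta$.
\end{itemize}
\end{corollary}

\subsection{Organization of the paper}
Section \ref{stat} introduces the spikes and a stationary supersolution adapted
to them. Section \ref{lin} contains two linear estimates. The solution $U$ is
constructed in Section \ref{exist}, and in Section \ref{minimal} we estimate the
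minimal solutions that branch off from it. The theorems are proved in Section
\ref{proofs}, and the corollary in Section \ref{opt}. Theorems \ref{sub} and
\ref{class} use only Lemma \ref{local} from the earlier sections.

\section{Steady states and barriers}\label{stat}

\subsection{An unstable steady state}
The Joseph--Lundgren exponent is
\[
p_{JL}(n):=1+\frac4{n-4-2\sqrt{n-1}}\quad\text{if }n\ge11,\qquad
p_{JL}(n):=\infty\quad\text{if }n\le10.
\]
Until the end of Section \ref{minimal}, except in Lemma \ref{local}, we assume
that
\begin{equation}\label{range}
p_S(n)\le p<p_{JL}(n),\qquad\int_0^\infty\frac{dr}{h(r)}<\infty.
\end{equation}
The upper bound on $p$ will be removed in Section \ref{proofs}.

We use the following classical facts, see \cite[Section 9]{QS}. The equation
$\Delta\phi+\phi^p=0$ has a smooth, positive, radially decreasing solution $\phi$
in $\R^n$ with $\phi(0)=1$. Every positive radial classical solution has the form
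$\lambda^\theta\phi(\lambda x)$ with $\lambda>0$. Moreover,
\begin{align}
&\phi(r)=\Big(1+\frac{r^2}{n(n-2)}\Big)^{-\theta}&&\text{if }p=p_S,\label{bubble}\\
&\lim_{r\to\infty}r^\theta\phi(r)=L,\quad L^{p-1}=\theta(n-2-\theta),
&&\text{if }p>p_S.\label{tail}
\end{align}
In both cases $c(1+r)^{-2\theta}\le\phi(r)\le C(1+r)^{-\theta}$.

\begin{lemma}\label{unstable}
There exist $A,\mu>0$, $\eps\in(0,\frac14)$ and a radial function
$\psi\in C^2(\overline{B(0,A)})$, vanishing on $\partial B(0,A)$, such that
\[
\Delta\psi+p\,[(1-2\eps)\phi]^{p-1}\psi=\mu\psi,\qquad 0<\psi\le\eps\phi
\qquad\text{in }B(0,A).
\]
\end{lemma}

\begin{proof}
Farina \cite{F} proved that, for $1<p<p_{JL}(n)$, the only stable $C^2$ solution
of $-\Delta u=|u|^{p-1}u$ in $\R^n$ is zero. Hence there is
$\zeta\in C^1_c(\R^n)$ with $\int|\nabla\zeta|^2<p\int\phi^{p-1}\zeta^2$. For small
$\eps$ the same inequality holds with $(1-2\eps)\phi$ in place of $\phi$. Choose a
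ball $B(0,A)$ containing the support of $\zeta$, and let $\psi$ be a small positive
multiple of the principal Dirichlet eigenfunction in that ball.
\end{proof}

We extend $\psi$ by zero to $\R^n$.

\subsection{The spikes}
The index $j$ always ranges over the integers $j\ge J$, where $J$ is large. Set
\[
D_j:=4^j,\quad x_j:=4D_je_1,\quad r_j:=|x-x_j|,\quad
\lambda_j:=\min\{h(D_j),D_j^2\},\quad\tau_j:=\frac{D_j}{\lambda_j}.
\]
The balls $B(x_j,2D_j)$ are pairwise disjoint, and $\lambda_j$ is nondecreasing.
Since
\[
\tau_j\le\frac1{D_j}+\frac43\int_{D_{j-1}}^{D_j}\frac{dr}{h(r)},
\]
we have, for large $J$,
\begin{equation}\label{sum}
\sum_j\tau_j<\infty,\qquad 4^j\le\lambda_j\le16^j.
\end{equation}
The letters $c,C,b$ denote positive constants that depend only on $n$ and $p$. A
time $T\in(0,1]$, also depending only on $n$ and $p$, will be fixed in Proposition
\ref{U}. All statements below hold for $J$ large enough in terms of $n,p,h,T$.

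Define
\[
\phi_j(x):=\lambda_j^\theta\phi(\lambda_j(x-x_j)),\qquad
\psi_j(x):=\lambda_j^\theta\psi(\lambda_j(x-x_j)).
\]
Then $\phi_j$ is a steady state, $\psi_j$ is supported in $B(x_j,1)$, and
\begin{equation}\label{phij}
\phi_j\le\min\{\lambda_j^\theta,Cr_j^{-\theta}\}\ \text{ in }\R^n,\qquad
\phi_j\ge cD_j^{-4\theta}\ \text{ in }B(x_j,D_j).
\end{equation}
We call the balls $B(x_j,2)$ the \emph{cores}, and put
\[
\cC:=\bigcup_jB(x_j,2),\qquad
\Lambda(x):=\begin{cases}\lambda_j&\text{if }x\in B(x_j,2),\\
1&\text{if }x\notin\cC.\end{cases}
\]
Note that $\Lambda(x)\le h(|x|)$.

\subsection{A stationary supersolution}
The following barrier will make our solutions global in time.

\begin{proposition}\label{barrier}
There is a continuous function $S$ with $-\Delta S\ge S^p$ in $\R^n$ and
\begin{equation}\label{Sbounds}
c\,(D_J+|x|)^{-b}\le S(x)\le C\Lambda(x)^\theta,
\end{equation}
which has the following property for every $j$.
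\begin{itemize}
\item[i)] If $p>p_S$, then $S=\phi_j$ in $B(x_j,2j)$.
\item[ii)] If $p=p_S$, then $S\ge\kappa\lambda_j^\theta\phi(\lambda_jr_j)^{3/4}$ in
$\R^n$, where $\kappa=\kappa(n)>0$.
\end{itemize}
\end{proposition}

\begin{proof}
For positive numbers $H_j,\varrho_j$, H\"older's inequality gives
\begin{equation}\label{holder}
\Big(\sum_jH_j\Big)^p\le\Big(\sum_j\varrho_j^{-2}H_j\Big)
\Big(\sum_j\varrho_j^\theta H_j\Big)^{p-1}.
\end{equation}
We also note that, at any given point, $r_j<D_j$ for at most one $j$.

Let $p>p_S$. Put $\gamma:=(n-2)/2$ and $\nu:=\gamma-\theta>0$. Since
$L^{p-1}=\theta(2\gamma-\theta)<\gamma^2$, we can fix $M\in(L,\gamma^\theta)$. Let
\[
H_j:=Mr_j^{-\theta}(2j/r_j)^\nu,\qquad H:=\sum_jH_j,\qquad
\eta_J:=\sum_j(2j/D_j)^\nu.
\]
Then $-\Delta H_j=\gamma^2r_j^{-2}H_j$ away from $x_j$, and $\eta_J\to0$ as
$J\to\infty$. On the set where $r_j\ge2j$ for all $j$ we have
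\[
H\le\sum_jr_j^\theta H_j\le M(1+\eta_J)\le\gamma^\theta.
\]
By \eqref{holder} with $\varrho_j=r_j$, it follows that $-\Delta H\ge H^p$ there.

Define $\omega>1$ by $M\omega^{-\nu}=L/2$. On the sphere $r_j=2j$ we have
$r_j^\theta H\ge M$. On the sphere $r_j=2\omega j$ we have $r_j\le r_i$ for all $i$,
so that $r_j^\theta H\le L/2+M\eta_J$. By \eqref{tail}, for large $J$ we thus have
$\phi_j<H$ on the first sphere and $\phi_j>H$ on the second. Set
\[
S:=\begin{cases}
\phi_j&\text{if }r_j\le2j,\\
\min\{\phi_j,H\}&\text{if }2j\le r_j\le2\omega j,\\
H&\text{elsewhere}.
\end{cases}
\]
Near every point, $S$ is a supersolution or the minimum of two supersolutions.
The bounds \eqref{Sbounds} follow from \eqref{phij} and from
$Mr_J^{-\gamma}\le H\le\gamma^\theta$, valid wherever $H$ is used.

Let $p=p_S$. By \eqref{bubble}, the function $Q:=\phi^{3/4}$ satisfies
\[
-\Delta Q=\Big(\tfrac34\phi^{p-1}+\tfrac3{16}|\nabla\log\phi|^2\Big)Q
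\ge c(1+r)^{-2}Q,
\]
and is comparable to $(1+r)^{-3\theta/2}$. Put
$H_j:=\lambda_j^\theta Q(\lambda_jr_j)$ and $\varrho_j:=\lambda_j^{-1}+r_j$. Then
\[
-\Delta H_j\ge c\varrho_j^{-2}H_j,\qquad
\sum_j\varrho_j^\theta H_j\le C\sum_j(1+\lambda_jr_j)^{-\theta/2}\le C.
\]
By \eqref{holder}, $S:=\kappa\sum_jH_j$ is a supersolution for small $\kappa$. The
upper bound in \eqref{Sbounds} holds because $\varrho_j\ge1/\Lambda$ for all $j$.
The lower bound follows from $S\ge\kappa H_J$.
\end{proof}

\section{Linear estimates}\label{lin}

The first lemma bounds the effect of distant boundary values.

\begin{lemma}\label{local}
Let $n\ge1$, $K\ge0$ and $s<t$. Let $w$ be continuous in
$\overline{B(x,\rho)}\times[s,t]$. Suppose that in the interior $w_t$ and $D^2w$
are locally square integrable and $|w_t-\Delta w|\le K|w|$. Then, with
$C_n=2\cdot5^{n/2}$,
\[
|w(x,t)|\le e^{K(t-s)}\Big(\sup_{B(x,\rho)}|w(\cdot,s)|
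+C_n\,e^{-\frac{\rho^2}{5(t-s)}}\sup_{\partial B(x,\rho)\times[s,t]}|w|\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $x=0$ and $s=0$. By Kato's inequality,
$e^{-K\sigma}|w(\cdot,\sigma)|$ is a subsolution of the heat equation. For
$\delta>0$, consider the caloric function
$2e^{(\sigma+\delta)\Delta}\one_{\{|y|>\rho\}}$. It is at least $1$ on
$\partial B(0,\rho)$, because the complement of the ball contains every exterior
tangent half-space. Its value at the origin is at most
$C_ne^{-\rho^2/(5(\sigma+\delta))}$, as one sees by writing
$\frac14=\frac15+\frac1{20}$ in the Gauss kernel. Apply the maximum principle and
let $\delta\to0$.
\end{proof}

Now let $V:=p\phi_j^{p-1}$ in $B(x_j,2)$ and $V:=0$ outside $\cC$. By
\eqref{phij},
\begin{equation}\label{V}
V\le C\ \text{ outside }\bigcup_jB(x_j,1),\qquad
V\le C\Lambda(y)^2\ \text{ in }B(y,1)\text{ for every }y.
\end{equation}
Solutions of the Cauchy problem for $\partial_t-\Delta-V$ can grow like
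$e^{\mu\lambda_j^2t}$ near $x_j$. For the anti-periodic problem the loss is only a
power of $\lambda_j$.

\begin{lemma}\label{anti}
There is $T_1=T_1(n,p)\in(0,1]$ with the following property. Let $0<T\le T_1$,
let $\Omega$ be a ball, and let $W>0$ be a function on $\R^n$ such that $\log W$ is
$1$-Lipschitz. For every $f\in L^\infty(\Omega\times(0,T))$ the problem
\begin{equation}\label{AP}
\begin{cases}
v_t-\Delta v-Vv=f&\text{in }\Omega\times(0,T),\\
v=0&\text{on }\partial\Omega\times(0,T),\\
v(\cdot,T)=-v(\cdot,0)&\text{in }\Omega
\end{cases}
\end{equation}
has a unique solution $v=:\mathcal Gf$ in
$H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2(\Omega)\cap H^1_0(\Omega))$, and
\begin{equation}\label{APest}
|\mathcal Gf|\le C\,T^{\frac4{n+4}}\,\|f/W\|_\infty\,\Lambda^{n/2}W
\qquad\text{in }\Omega\times[0,T].
\end{equation}
\end{lemma}

\begin{proof}
The Dirichlet realization $\mathcal L$ of $\Delta+V$ in $L^2(\Omega)$ is
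self-adjoint and bounded above. Let $v^0$ solve the first two equations in
\eqref{AP} with zero initial datum. It belongs to the stated space, and
$v^0(T)\in H^1_0(\Omega)$. By the spectral theorem, $(I+e^{T\mathcal L})^{-1}$ is
bounded on $L^2(\Omega)$ and on $H^1_0(\Omega)$. The unique solution of \eqref{AP}
is therefore
\[
v(t)=v^0(t)-e^{t\mathcal L}(I+e^{T\mathcal L})^{-1}v^0(T).
\]

To prove \eqref{APest}, assume that $|f|\le W$ and fix $y\in\Omega$. We need a
weight that is constant on each core. Let $\pi:\R^n\to\R^n$ be the identity
outside the balls $B(x_j,4)$, and the radial map $r_j\mapsto2(r_j-2)_+$ in
$B(x_j,4)$. It is $2$-Lipschitz and $|\pi(x)-x|\le2$. Set
\[
m(x):=\frac{e^{-|\pi(x)-y|}}{W(\pi(x))}.
\]
Then $|\nabla m|\le4m$, $\nabla m=0$ in $\cC$, and
\begin{equation}\label{m}
e^{-4}\le m(x)W(x)e^{|x-y|}\le e^4.
\end{equation}
Let $\zeta:=\min\{1,\min_j(r_j-1)_+\}$. It vanishes in the balls $B(x_j,1)$ and
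equals $1$ outside $\cC$. We write $\|\cdot\|$ for the norm of
$L^2(\Omega\times(0,T))$.

Multiply the equation by $m^2v_t$ and integrate. The quantity
$\int_\Omega m^2(|\nabla v|^2-Vv^2)\,dx$ has the same value at $t=0$ and $t=T$, so
\[
\|mv_t\|^2=\iint m^2fv_t-2\iint m\,v_t\,\nabla m\cdot\nabla v.
\]
Since $|\nabla m|\le4m\zeta$, we obtain
\begin{equation}\label{e1}
\|mv_t\|\le\|mf\|+8\|m\zeta\nabla v\|.
\end{equation}
Next multiply the equation by $m^2\zeta^2v$. The terms at $t=0$ and $t=T$ cancel
again, and
\[
\|m\zeta\nabla v\|^2=\iint m^2\zeta^2(Vv^2+fv)
-2\iint m\zeta\,v\,\nabla(m\zeta)\cdot\nabla v.
\]
Here $\zeta^2V\le C$ by \eqref{V}, and $|\nabla(m\zeta)|\le5m$. Hence
\begin{equation}\label{e2}
\|m\zeta\nabla v\|\le C\big(\|mv\|+\|mf\|\big).
\end{equation}
Finally, anti-periodicity gives $2v(t)=\int_0^tv_t-\int_t^Tv_t$, whence
\begin{equation}\label{e3}
\sup_t\|mv(t)\|_{L^2(\Omega)}\le\sqrt T\,\|mv_t\|,\qquad\|mv\|\le T\|mv_t\|.
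\end{equation}
If $T_1$ is small, \eqref{e1}--\eqref{e3} yield $\|mv_t\|\le C\|mf\|$. By \eqref{m},
$\|mf\|\le C\sqrt T$. Using \eqref{m} and \eqref{e3} once more, we find
\begin{equation}\label{L2}
\sup_t\|v(t)\|_{L^2(B(y,1)\cap\Omega)}\le C\,T\,W(y).
\end{equation}

Extend $v$ and $f$ to all times by $v(t+T)=-v(t)$ and $f(t+T)=-f(t)$, and by zero
outside $\Omega$. Then $(\partial_t-\Delta)|v|\le V|v|+W$ in $\R^n\times\R$. Put
$\ell:=T^{2/(n+4)}/\Lambda(y)\le1$. By \eqref{V}, $\ell^2V\le C$ in $B(y,\ell)$. The
mean value inequality for subsolutions in $B(y,\ell)\times(t-\ell^2,t]$ and
\eqref{L2} give
\[
|v(y,t)|\le C\big(\ell^{-n/2}T+\ell^2\big)W(y)
\le C\,T^{\frac4{n+4}}\Lambda(y)^{n/2}W(y).\qedhere
\]
\end{proof}

\section{Existence of a solution with persistent spikes}\label{exist}

We first solve a problem in which the source is frozen in the cores, so that
there is no instability. Let $\chi_j$ be smooth cutoff functions with values in
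$[0,1]$, equal to $1$ in $B(x_j,j)$, supported in $B(x_j,j+1)$, and uniformly
bounded in $C^2$. Set
\[
\Phi:=\sum_j\chi_j\phi_j,\qquad a:=\Phi+\Big(1-\sum_j\chi_j\Big)\frac S2.
\]
By \eqref{phij} and \eqref{Sbounds}, after increasing $b$ if necessary,
\begin{equation}\label{alow}
a(x)\ge c\,(D_J+|x|)^{-b}.
\end{equation}

\begin{lemma}\label{Z}
There is $T_2=T_2(n,p)\in(0,T_1]$ such that, for $T\le T_2$, the problem
\begin{equation}\label{frozen}
Z_t-\Delta Z=\one_{\cC}\,\Phi^p+\one_{\R^n\setminus\cC}\,Z_+^p
\quad\text{in }\R^n\times(0,T),\qquad Z(\cdot,0)=a,
\end{equation}
has a continuous distributional solution $Z=\Phi+z$ with $|z|\le C$ and
\begin{equation}\label{zsmall}
|z|\le Ce^{-\frac{(j-2)^2}{5T}}\qquad\text{in }\overline{B(x_j,2)}\times[0,T].
\end{equation}
\end{lemma}

\begin{proof}
The function $z$ has to solve
\[
z_t-\Delta z=\one_{\R^n\setminus\cC}\big[(\Phi+z)_+^p-\Phi^p\big]+E,\qquad
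z(\cdot,0)=a-\Phi,
\]
where $E:=\Delta\Phi+\Phi^p$. By \eqref{phij} and interior elliptic estimates,
$\phi_j$ and $\nabla\phi_j$ are uniformly bounded outside $B(x_j,2)$. Hence
$|E|\le C$ in $\R^n$ and $\Phi\le C$ outside $\cC$. Also $|a-\Phi|\le C$ by
\eqref{Sbounds}. The contraction principle, applied to the Duhamel formula, gives
a continuous solution with $|z|\le C$ up to a time $T_2(n,p)$. Both $E$ and
$a-\Phi$ vanish in $B(x_j,j)$, so $|z_t-\Delta z|\le C|z|$ there. Lemma \ref{local}
with $s=0$ and $\rho=j-2$ gives \eqref{zsmall}.
\end{proof}

For $k=6,7$ we introduce the weights
\[
W_k(x):=\sum_j\exp\Big(-\frac{j^2}{kT}-r_j\Big).
\]
Their logarithms are $1$-Lipschitz. In $B(x_j,D_j)$ we have $r_i\ge4^j$ for
$i\ne j$, and therefore
\begin{equation}\label{W1}
W_k\le2e^{-\frac{j^2}{kT}}\qquad\text{in }B(x_j,D_j).
\end{equation}
Since $D_J+|x|\le5D_j+r_j$ for all $j$, we also have
\begin{equation}\label{W2}
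\sup_{x\in\R^n}\,(D_J+|x|)^b\,W_k(x)\to0\qquad\text{as }J\to\infty.
\end{equation}
By \eqref{sum}, any fixed power of $\lambda_j$ or $D_j$ is $e^{O(j)}$. Such factors
are negligible when comparing expressions $e^{-j^2/(kT)}$ with different values of
$k$. We use this repeatedly.

\begin{proposition}\label{U}
There is $T=T(n,p)\in(0,T_2]$ such that, for all large $J$, the equation
$U_t-\Delta U=U^p$ has a positive solution $U\in C(\R^n\times[0,T])$, smooth for
$t>0$, with
\begin{equation}\label{Uest}
|U-Z|\le W_7\ \text{ in }\R^n\times[0,T],\qquad
|U-\phi_j|\le\frac{\phi_j}j\ \text{ in }B(x_j,2)\times[0,T].
\end{equation}
In particular $U\le C\Lambda^\theta$.
\end{proposition}

\begin{proof}
The function $Z+v$ solves $U_t-\Delta U=U_+^p$ if $v_t-\Delta v-Vv=N(v)$, where
\[
N(v):=\begin{cases}
(\phi_j+z+v)_+^p-\phi_j^p-p\phi_j^{p-1}v&\text{in }B(x_j,2),\\
(Z+v)_+^p-Z_+^p&\text{outside }\cC.
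\end{cases}
\]
Fix a ball $\Omega$. On $L^\infty(\Omega\times(0,T))$ we use the norm
$\|v\|_*:=\|v/(\Lambda^{n/2}W_6)\|_\infty$. We claim that, if
$\|v_1\|_*,\|v_2\|_*\le1$, then
\begin{equation}\label{N}
|N(0)|\le W_6,\qquad|N(v_1)-N(v_2)|\le C\|v_1-v_2\|_*W_6.
\end{equation}
Outside $\cC$ this is clear, since there $N(0)=0$, $\Lambda=1$, $|Z|\le C$ and
$W_6\le1$. In $B(x_j,2)$, estimates \eqref{zsmall}, \eqref{W1} and \eqref{phij}
give
\begin{equation}\label{core}
|z|+\Lambda^{n/2}W_6\le e^{-\frac{j^2}{7T}-2}\le\min\Big\{W_7,\frac{\phi_j}j\Big\}.
\end{equation}
Consequently, in $B(x_j,2)$ and for $|v|\le\Lambda^{n/2}W_6$,
\begin{gather*}
|N(0)|\le C\lambda_j^2e^{-\frac{(j-2)^2}{5T}}\le e^{-\frac{j^2}{6T}-2}\le W_6,\\
|\partial_vN(v)|=p\,\big|(\phi_j+z+v)^{p-1}-\phi_j^{p-1}\big|
\le C\phi_j^{p-2}e^{-\frac{j^2}{7T}}\le\lambda_j^{-n/2}.
\end{gather*}
This proves \eqref{N}.

The constants in \eqref{APest} and \eqref{N} do not depend on $T$, $J$ or $\Omega$.
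We can therefore fix $T=T(n,p)$ so small that, for large $J$, the map
$v\mapsto\mathcal GN(v)$ is a contraction of the closed unit ball of
$\|\cdot\|_*$ into itself. Let $v_\Omega$ be its fixed point, extended
anti-periodically in time. Both $v_\Omega$ and $(\partial_t-\Delta)v_\Omega$ are
locally bounded in $\Omega\times\R$, uniformly in $\Omega$. By interior parabolic
estimates, $v_\Omega$ converges locally uniformly to a function $v$ along a
sequence of balls exhausting $\R^n$.

The function $U:=Z+v$ is continuous and solves $U_t-\Delta U=U_+^p$. It satisfies
\eqref{Uest}, by \eqref{core} and $W_6\le W_7$. By \eqref{alow} and \eqref{W2},
$U(\cdot,0)\ge a-W_7>0$. Since $U$ is a supersolution of the heat equation and is
bounded below, it is positive. Smoothness for $t>0$ follows from parabolic
regularity. Finally, $U\le\Phi+C\le C\Lambda^\theta$.
\end{proof}

\section{Estimates for minimal solutions}\label{minimal}

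We recall the construction of minimal solutions. Let $g\ge0$ be continuous, and
suppose that on a time interval starting at $s$ there is a nonnegative
supersolution $\overline u$ of $u_t-\Delta u=u^p$ with $\overline u(\cdot,s)\ge g$.
Let $\xi_N$ be a continuous cutoff function with values in $[0,1]$, equal to $1$
in $B(0,D_N)$ and supported in $B(0,2D_N)$. Let $u^N$ solve the equation in
$B(0,7D_N)$, with zero boundary values and $u^N(\cdot,s)=\xi_Ng$. By comparison,
$u^N$ exists on the whole time interval and $u^N\le u^{N+1}\le\overline u$. By local
parabolic estimates, the limit is a solution that takes the datum $g$
continuously. It lies below every such $\overline u$, and we call it the
\emph{minimal solution}.

Let $T$ and $U$ be given by Proposition \ref{U}. For $s\in[T/8,T/4]$, let $u_s$ be
equal to $U$ for $0\le t\le s$, and to the minimal solution with datum
$U(\cdot,s)$ for $s\le t\le T$. Put
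\[
c_*:=1+\frac{50}\mu,\qquad \delta_j:=c_*\sum_{i\ge j}\tau_i.
\]
By \eqref{sum}, $\delta_j\to0$. We take $J$ so large that $\delta_J\le T/4$ and
$1/J\le\eps$.

\begin{proposition}\label{cascade}
For every $s\in[T/8,T/4]$ and every $j\ge J$,
\[
u_s(\cdot,t)\le U(\cdot,t)-\psi_j\qquad\text{for all }t\in[s+\delta_j,T].
\]
\end{proposition}

\begin{proof}
Let $N>J$, let $u^N$ be the above approximation for $g=U(\cdot,s)$, extended by
zero, and put $w:=U-u^N\ge0$. All times below belong to $[s,T]$.

\emph{Step 1: amplification.} Let $j\le N$, and suppose that
$w(\cdot,t')\ge\beta_0\psi_j$ with $0<\beta_0\le1$. We claim that
\begin{equation}\label{ampl}
w(\cdot,t)\ge\beta(t)\psi_j\quad\text{for }t\ge t',\qquad
\beta(t):=\min\big\{1,\beta_0e^{\mu\lambda_j^2(t-t')}\big\}.
\end{equation}
In $B(x_j,A/\lambda_j)$ we have $U-\beta\psi_j\ge(1-2\eps)\phi_j$, by \eqref{Uest}
and Lemma \ref{unstable}. Since $\beta'\le\mu\lambda_j^2\beta$, the same lemma and
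convexity give
\[
(\partial_t-\Delta)(\beta\psi_j)\le p\,[(1-2\eps)\phi_j]^{p-1}\beta\psi_j
\le U^p-(U-\beta\psi_j)^p.
\]
Thus $U-\beta\psi_j$ is a supersolution in that ball. It lies above $u^N$ at time
$t'$ and on the lateral boundary, so \eqref{ampl} follows by comparison.

\emph{Step 2: transmission.} The extension of $u^N$ by zero satisfies
$(\partial_t-\Delta)u^N\le(u^N)^p\le U^p$ in $\R^n$. Hence $w$ is a nonnegative
supersolution of the heat equation, and
\begin{equation}\label{heat}
w(\cdot,t'+\tau)\ge e^{\tau\Delta}w(\cdot,t').
\end{equation}
Let $j<N$ and suppose that $w(\cdot,t')\ge\psi_{j+1}$. The distance between a point
of $B(x_j,1)$ and a point of $B(x_{j+1},1)$ is at most $14D_j$. Moreover
$\int\psi_{j+1}=c\lambda_{j+1}^{\theta-n}$, $\tau_j\le1$ and
$\psi_j\le\lambda_{j+1}^\theta$. Therefore, in $B(x_j,1)$,
\[
w(\cdot,t'+\tau_j)\ge c\,\lambda_{j+1}^{\theta-n}\,e^{-49D_j^2/\tau_j}
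\ge c\,\lambda_{j+1}^{-n}e^{-49D_j\lambda_j}\psi_j\ge e^{-50D_j\lambda_j}\psi_j.
\]
With $\beta_0=e^{-50D_j\lambda_j}$, the function $\beta$ of Step 1 reaches the value
$1$ after a time $50\tau_j/\mu$. Hence $w(\cdot,t)\ge\psi_j$ for
$t\ge t'+c_*\tau_j$.

\emph{Step 3: conclusion.} Since $\xi_N=0$ in $B(x_N,1)$, we have
$w(\cdot,s)=U(\cdot,s)\ge\psi_N$ there. By downward induction, for $J\le j<N$,
\[
w(\cdot,t)\ge\psi_j\qquad\text{for }t\ge s+c_*\sum_{i=j}^{N-1}\tau_i.
\]
In particular this holds for $t\ge s+\delta_j$, and we let $N\to\infty$.
\end{proof}

Next we show that at time $T$ the solutions $u_s$ lie below the barrier.

\begin{proposition}\label{below}
If $J$ is large enough, then $u_s(\cdot,T)\le S$ for every $s\in[T/8,T/4]$.
\end{proposition}

\begin{proof}
Note that Proposition \ref{cascade} applies to all $j\ge J$ and all
$t\in[T/2,T]$.

\emph{Case 1: $p>p_S$.} Let $w:=U-u_s$ and $g:=S-Z$. In view of \eqref{Uest}, it is
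enough to prove that
\begin{equation}\label{goal}
w(\cdot,T)+g(\cdot,T)\ge W_7.
\end{equation}
The function $w$ is a nonnegative supersolution of the heat equation. By
Proposition \ref{barrier}-i), $g$ is bounded and
$g(\cdot,0)=(1-\sum_j\chi_j)S/2\ge0$. By \eqref{frozen},
\[
g_t-\Delta g\ge\one_{\R^n\setminus\cC}\,(S^p-Z_+^p)=q\,g
\]
for a bounded function $q\ge0$. It follows that $g\ge0$, and then that
$g(\cdot,T)\ge e^{T\Delta}g(\cdot,0)$. By \eqref{Sbounds},
\begin{equation}\label{g0}
g(x,0)\ge c\,(D_J+|x|)^{-b}\qquad\text{outside }\bigcup_jB(x_j,j+1).
\end{equation}

If $r_j\le j/2$ for some $j$, then
\[
w(x,T)\ge\big(e^{\frac T2\Delta}\psi_j\big)(x)
\ge c\,\lambda_j^{-n}e^{-\frac{(j/2+1)^2}{2T}}\ge2e^{-\frac{j^2}{7T}}.
\]
If $j/2\le r_j\le j+2$ for some $j$, then \eqref{g0} holds in a unit ball contained
in $B(x,j/2+3)$, and
\[
g(x,T)\ge c\,D_j^{-b}e^{-\frac{(j/2+3)^2}{4T}}\ge2e^{-\frac{j^2}{7T}}.
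\]
In both situations \eqref{goal} follows from \eqref{W1}. At all other points
\eqref{g0} holds in $B(x,1)$. Hence $g(x,T)\ge c(D_J+|x|)^{-b}$, and \eqref{goal}
follows from \eqref{W2}.

\emph{Case 2: $p=p_S$.} Choose $A_1=A_1(n)$ with $\phi(A_1)^{1/4}\le\kappa/4$. By
Proposition \ref{barrier}-ii),
\begin{equation}\label{quarter}
\phi_j\le S/4\qquad\text{where }\lambda_jr_j\ge A_1.
\end{equation}
In particular $a\le S/2$ outside $\cC$. On $\partial\cC$ we have $Z\le S/2$, by
\eqref{quarter}, \eqref{zsmall} and \eqref{Sbounds}. Outside $\cC$, the function $Z$
is a bounded solution of $Z_t-\Delta Z=Z_+^p$ and $S/2$ is a bounded
supersolution. Therefore $Z\le S/2$ there, and \eqref{Uest} and \eqref{W2} give
$u_s\le U\le S$ outside $\cC$. In $B(x_j,2)$ we have $u_s\le2\phi_j$, which is at
most $S$ where $\lambda_jr_j\ge A_1$. It remains to show that
\begin{equation}\label{drop}
u_s(\cdot,T)\le\kappa\,\phi(A_1)^{3/4}\lambda_j^\theta
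\qquad\text{in }B(x_j,A_1/\lambda_j)
\end{equation}
for all $j\ge J$ and all $s$, provided $J$ is large.

Suppose that \eqref{drop} fails along a sequence of triples $(J,j,s)$ with
$J\to\infty$. The rescaled functions
\[
\lambda_j^{-\theta}u_s\big(x_j+y/\lambda_j,\ T+\sigma/\lambda_j^2\big),\qquad
|y|<2\lambda_j,\quad-\lambda_j^2T/2\le\sigma\le0,
\]
solve the equation. By \eqref{Uest} and Proposition \ref{cascade}, they lie between
$0$ and $(1+1/j)\phi-\psi$. A subsequence converges locally uniformly in
$\R^n\times(-\infty,0]$ to a solution $\tilde u$ with
$0\le\tilde u\le\phi-\psi$ and $\tilde u(\cdot,0)\not\equiv0$.

As in Step 1 above, $\phi-\psi$ is a stationary supersolution in $B(0,A)$. It is
one in $\R^n$ as well, because the part of $\Delta\psi$ carried by
$\partial B(0,A)$ is nonnegative. The bounded solution $Y$ with datum $\phi-\psi$
therefore decreases in time to a radial steady state $Y_\infty$, with
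$0\le Y_\infty\le\phi-\psi$. If $Y_\infty\not\equiv0$, then
$Y_\infty=\lambda^\theta\phi(\lambda\,\cdot)$ with $\lambda<1$. By \eqref{bubble},
$Y_\infty/\phi$ would tend to $\lambda^{-\theta}>1$ at infinity, which is
impossible. Thus $Y_\infty=0$. By comparison,
$\tilde u(\cdot,0)\le Y(\cdot,\sigma)$ for every $\sigma>0$. Hence
$\tilde u(\cdot,0)\equiv0$, a contradiction.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{non}]
Assume first that $p<p_{JL}(n)$, so that \eqref{range} holds. Fix $T$ and $J$ as in
Section \ref{minimal}. By Proposition \ref{below}, we can continue $u_s$ to all
$t\ge T$ as the minimal solution with datum $u_s(\cdot,T)$, which stays below $S$.

The resulting function is continuous and solves the equation for $t\ne s,T$. It is
thus a distributional solution in $\R^n\times(0,\infty)$. It is positive by the
strong maximum principle, hence smooth. By Proposition \ref{U} and
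\eqref{Sbounds},
\[
u_s\le C\Lambda^\theta\le Ch(|x|)^\theta\qquad\text{for all times}.
\]

Let $s<s'$. Then $u_s=u_{s'}$ for $t\le s$. Using minimality first on $[s,T]$ and
then on $[T,\infty)$, we get $u_s\le u_{s'}$ for all times. For $t\in(s,s']$ we have
$u_{s'}(\cdot,t)=U(\cdot,t)$, and Proposition \ref{cascade} with large $j$ shows that
$u_s(\cdot,t)\not\equiv u_{s'}(\cdot,t)$. Since $u_{s'}-u_s$ is a nonnegative
supersolution of the heat equation, it is positive for all $t>s$. The theorem
therefore holds with
\[
\sigma_0:=T/8,\qquad u_0:=U(\cdot,\sigma_0),\qquad
u^{(\sigma)}(x,t):=u_{\sigma_0+\sigma}(x,\sigma_0+t).
\]

For general $p\ge p_S(n)$ we reduce the dimension, as is done for entire solutions
in \cite{FY,PQ}. Let $k\in\{3,\dots,n\}$ be the smallest integer with
$p\ge p_S(k)$. Then $p<p_{JL}(k)$. This is trivial for $k\le10$, while for $k\ge11$
\[
p<p_S(k-1)=1+\frac4{k-3}<p_{JL}(k).
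\]
We take the solutions already constructed in $\R^k$ and regard them as functions on
$\R^n$ that do not depend on the last $n-k$ variables. The growth bound is
preserved because $h$ is nondecreasing.
\end{proof}

In the next two proofs $T$ is again the time in \eqref{P}, and constants may
depend on the solutions. Let $u,\tilde u$ be solutions with the same datum and let
$w:=u-\tilde u$. Then $w(\cdot,0)=0$ and
\begin{equation}\label{diff}
|w_t-\Delta w|\le p\max\{u,\tilde u\}^{p-1}|w|.
\end{equation}
We iterate Lemma \ref{local} over nested cylinders, in the manner of T\"acklind
\cite{Ta}. For uniqueness classes of the heat equation that allow growth as
$t\to0$, see \cite{Ch}.

\begin{proof}[Proof of Theorem \ref{sub}]
Quittner \cite{Q}, building on \cite{PQS}, proved that for $1<p<p_S$ every
nonnegative classical solution in $\R^n\times(0,T)$ satisfies
\[
u(x,s)\le C(n,p)\big(s^{-\theta/2}+(T-s)^{-\theta/2}\big),
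\]
where the last term is zero if $T=\infty$. Fix $x\in\R^n$ and $t\in(0,T)$. By
\eqref{diff} there is $K>0$ such that, at all times $s\in(0,t]$,
\begin{equation}\label{univ}
|w|\le Ks^{-\theta/2},\qquad|w_t-\Delta w|\le\frac Ks|w|\qquad\text{in }\R^n.
\end{equation}
Given $\rho\ge1$, put
\[
t_k:=2^{-k}t,\qquad R_k:=\rho\sum_{i=0}^{k-1}2^{-i/4}\le7\rho,\qquad
M_k:=\max_{|y-x|\le R_k}|w(y,t_k)|,
\]
so that $M_0=|w(x,t)|$. Lemma \ref{local}, applied on $[t_{k+1},t_k]$ in balls of
radius $2^{-k/4}\rho$, gives
\[
M_k\le e^K\Big(M_{k+1}+C_nK\,t_{k+1}^{-\theta/2}\,e^{-2^{k/2}\rho^2/(5t)}\Big).
\]
Both solutions are bounded in $\overline{B(x,7\rho+1)}\times[0,t]$. Lemma
\ref{local}, applied on $[0,t_k]$ in unit balls, thus gives
$M_k\le C_\rho e^{-1/(5t_k)}$, with $C_\rho$ independent of $k$. Hence
$e^{Kk}M_k\to0$, and iteration yields
\[
|w(x,t)|\le C_nK\sum_{k=0}^\infty e^{K(k+1)}\,t_{k+1}^{-\theta/2}\,
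e^{-2^{k/2}\rho^2/(5t)}.
\]
The series converges for $\rho=1$. By dominated convergence it tends to zero as
$\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Fix $t\in(0,T)$. By \eqref{diff} there is $K>0$ such that
\[
|w|\le Kh(|x|)^\theta,\qquad|w_t-\Delta w|\le Kh(|x|)^2|w|
\qquad\text{in }\R^n\times(0,t].
\]
Choose $\eta>0$ with $\frac1{5\eta}-2K\eta\ge2$. Given $R\ge1$, put $t_0:=t$ and
\[
R_k:=2^kR,\qquad h_k:=h(R_{k+1}),\qquad
t_{k+1}:=\Big(t_k-\eta\frac{R_k}{h_k}\Big)_+,\qquad
M_k:=\max_{|x|\le R_k}|w(x,t_k)|.
\]
Since $R_k/h_k\ge\frac12\int_{R_{k+1}}^{R_{k+2}}dr/h(r)$, condition \eqref{osgood}
shows that there is a first index $N$ with $t_N=0$. Then $M_N=0$. For $k<N$, Lemma
\ref{local} with $\rho=R_k$ gives
\[
M_k\le e^{K\eta R_kh_k}\Big(M_{k+1}+C_nK\,h_k^\theta\,e^{-R_kh_k/(5\eta)}\Big).
\]
We iterate this inequality, using $\sum_{i\le k}R_ih_i\le2R_kh_k$ and
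$2R_kh_k\ge R_k+h_k$. The result is
\[
\max_{|x|\le R}|w(x,t)|\le C_nK\sum_{k=0}^\infty h_k^\theta e^{-2R_kh_k}
\le C\sum_{k=0}^\infty e^{-2^kR},
\]
with $C$ independent of $R$. Letting $R\to\infty$, we obtain $w(\cdot,t)=0$.
\end{proof}

\section{Consequences and optimality}\label{opt}

\begin{proof}[Proof of Corollary \ref{cor}]
The solutions $u^{(0)}$ and $u^{(\sigma_0)}$ of Theorem \ref{non} differ at every
positive time, so they give non-uniqueness on every interval $[0,T)$. Item (a)
follows from Theorem \ref{sub} and from Theorem \ref{non} with $h(r)=(1+r)^2$. The
first assertion in (b) follows from Theorems \ref{class} and \ref{non}. For the
second, take
\[
h(r)=(1+r)^{\alpha/\theta}[\log(e+r)]^{\beta/\theta}.
\]
Then \eqref{osgood} holds exactly when $\alpha<\theta$, or $\alpha=\theta$ and
$\beta\le\theta$.
\end{proof}

\subsection{On the notion of solution}
The continuity at $t=0$ required in Definition \ref{def} cannot be replaced in
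Theorem \ref{sub} by convergence in $L^1$, as the example of \cite{HW} shows for
$1+2/n<p<p_S$.

For $p\ge p_S$, uniqueness is not restored by passing to the integral equation.
Indeed, if $h$ grows polynomially, then so do the solutions of Theorem \ref{non}.
By uniqueness for the linear heat equation in that class, all of them satisfy
\[
u(t)=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}u(s)^p\,ds.
\]

Finally, the datum constructed in Theorem \ref{non} is unbounded. We have not
addressed whether, for $p\ge p_S$, a bounded datum can have a second solution that
lies outside the classes of Theorem \ref{class}.

\end{document}
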